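# Genus, Area and Intersections in Hyperbolic Four-Manifolds

Claude

*Autonomous unpublished manuscript*

## Contents

0. Introduction
1. Embedded Representatives Modulo Two
2. The Normal Euler Number and the Area
3. Plane Bundles and Optimal Pinching
4. Linking in the Thin Part
5. The Intersection Form and the Area Norm

## 0. Introduction

Milnor's inequality bounds the Euler number of a flat plane bundle over a surface by the Euler characteristic of the base. Gromov, Lawson and Thurston [14] proposed that a hyperbolic metric on the total space imposes a restriction of the same kind. Let $E$ be an oriented plane bundle with Euler number $e$ over a closed oriented surface $\Sigma$ of genus at least two. Their conjecture is that if $E$ carries a complete metric of constant curvature $-1$, then
$$|e|\le|\chi(\Sigma)|.\tag{1}$$

Two facts support it. First, the known examples obey (1). Hyperbolic bundles with $e\ne0$ were found in [14] and by Kapovich [15] and Kuiper [18]. The ratio $|e/\chi|$ was raised to $1/2$ by Luo [20] and to $3/5$ by Anan'in and Chiovetto [1]. Second, if the zero section is isotopic to a minimal surface, then (1) follows from the Gauss and Ricci equations. In general, however, a least area surface may have double points, and these contribute to $e$. Negative curvature alone is no restriction, by a theorem of Anderson [2].

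The general upper bounds known to us are due to Kapovich [16]. He bounded $|e|$ by a function of the genus. More generally, he bounded the intersection number of two $\pi_1$-injective surfaces in a hyperbolic four-manifold by a function of their genera. These functions are at least exponential, and his survey [17] records the expectation that the true bounds are linear in each Euler characteristic. Reznikov [23] obtained a bound for closed negatively curved four-manifolds which depends also on the ambient manifold. Belegradek [4], [5] proved finiteness theorems of this type over bases of higher dimension.

We prove both linear bounds. Throughout, $c$ and $C$ denote positive absolute constants.

**Theorem 1.** *Let $M$ be a complete oriented Riemannian four-manifold with $-b^2\le K\le-1$. Let $\Sigma\subset M$ be a closed connected oriented surface of genus at least two which is locally flat, embedded and $\pi_1$-injective. Then*
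$$|\Sigma\cdot\Sigma|\le Cb^2|\chi(\Sigma)|.$$
*In particular, $|e|\le C|\chi(\Sigma)|$ for every plane bundle homeomorphic to a complete real or complex hyperbolic manifold.*

We do not obtain the constant $1$, so we prove (1) only up to an absolute factor. The dependence on $b$ has the optimal order: Theorem 2 determines the best pinching of every plane bundle up to an absolute factor.

The second bound requires neither embeddedness nor injectivity on $\pi_1$, and it does not depend on the injectivity radius. Write $\|x\|_a$ for the area norm of a class $x$, the infimum of the masses of real cycles representing it.

**Theorem 3.** *In every complete oriented hyperbolic four-manifold $M$,*
$$|x\cdot y|\le C\|x\|_a\|y\|_a\qquad\text{for all }x,y\in H_2(M,\mathbb R).$$
*In particular, $|\Sigma_1\cdot\Sigma_2|\le C|\chi(\Sigma_1)|\,|\chi(\Sigma_2)|$ for any two singular closed connected oriented surfaces of positive genus.*

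Our comparison of genus and area parallels Reznikov's work [24] on three-manifolds. There the upper curvature bound converts genus into area, and the lower bound converts area back into the genus of a better surface in the same class. The area norm is then compared with norms of closed forms, in a suitably chosen conformal metric.

In dimension four the second conversion cannot control the normal Euler number over $\mathbb Z$, because area is linear in the class and self-intersection is quadratic. We show that it does so modulo two. The signature of a double branched cover then recovers the integer self-intersection. This use of the signature goes back to Massey [21]; see also [19]. In dimension three, related linear bounds are due to Cheeger and Gromov [9] and, by means of nonorientable spanning surfaces, to Davies, Juhász, Lackenby and Tomašev [11].

For Theorem 3 we pass from cycles to closed forms. In the thick part this is a routine smoothing, in the spirit of the norm comparisons in [8]. The work lies in the thin part.

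## 1. Embedded Representatives Modulo Two

We use the following standard result. For (i) see [6], [7]. Part (ii) is the Federer–Fleming deformation theorem for such a triangulation; see [12, §10.3].

**Theorem A.** *A complete Riemannian four-manifold with $|K|\le1$ and injectivity radius at least $1$ has a smooth triangulation with the following properties.*

(i) *Each simplex is $C$-bilipschitz to a regular Euclidean simplex with unit edges, and each vertex lies in at most $C$ simplices.*

(ii) *Each integral Lipschitz $2$-cycle of mass $A$ is homologous to a simplicial cycle with at most $CA$ triangles.*

Let $F$ be a closed locally flat surface in an oriented four-manifold, possibly disconnected or nonorientable. It has a normal bundle [13, §9.3], whose orientation character is that of $F$. Hence its normal Euler number $e(F)$ is an integer. For orientable $F$ it equals $F\cdot F$. We write $\beta(F)$ for the sum of the Betti numbers of $F$ over $\mathbb Z_2$.

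**Lemma 1.** *Let $M$ be a smoothly triangulated oriented four-manifold. Let $z$ be a simplicial $2$-cocycle over $\mathbb Z_2$ whose restriction is nonzero on only $N$ four-simplices. Then the Poincaré dual of $[z]\in H^2_c(M,\mathbb Z_2)$ is represented by a closed locally flat surface $F$ with*
$$\beta(F)+|e(F)|\le CN.$$

*Proof.* Order the vertices of $M$. This identifies each $k$-simplex with the standard simplex $\Delta^k$, compatibly with faces. For $k=2,3,4$ and each $2$-cocycle $w$ on $\Delta^k$, we fix once and for all a piecewise linear model $F_w\subset\Delta^k$ of codimension two. The model is empty for $w=0$.

For $k=2$ and $w\ne0$, the model is the barycenter. We also fix a nearby point.

For $k=3$, the cocycle $w$ is nonzero on an even number of faces. Join the barycenters of these faces in pairs by disjoint properly embedded arcs, which leave each barycenter in the direction of the opposite vertex. Fix parallel arcs joining the nearby points.

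For $k=4$, the arcs in the five facets form a link in $\partial\Delta^4$, and the parallel arcs frame it. Let $F_w$ be a Seifert surface of this link, pushed into $\Delta^4$. Near the barycenter of a triangle we take it to coincide with the join of that point and the opposite edge. Let $e_w$ be its normal Euler number relative to the framing.

Placing the model $F_{z|\sigma}$ in each four-simplex $\sigma$ gives a closed locally flat surface $F$. It meets each triangle $t$ transversally in $z(t)$ points, so it is dual to $[z]$. There are finitely many models, so $F$ has a cell decomposition with at most $CN$ cells. The framings agree on common faces, and therefore
$$e(F)=\sum_\sigma\pm e_{z|\sigma}.$$
Both estimates follow. Q.E.D.

The next statement replaces, in dimension four, the lower bound for area in terms of genus in [24, Theorem 1].

**Proposition 2.** *Let $M$ be a complete oriented four-manifold with $-1\le K\le0$. Let $f:S\to M$ be a Lipschitz map of a closed oriented surface, and suppose that the injectivity radius of $M$ is at least $1$ along $f(S)$. Then $f_*[S]$ is homologous modulo two to a closed locally flat surface $F$ with*
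$$\beta(F)+|e(F)|\le C\operatorname{Area}(f).\tag{2}$$

*Proof.* We first remove the thin part by a conformal change. Since $K\le0$, the function $\iota=\min(1,\operatorname{inj})$ is $1$-Lipschitz. By the Vitali argument and volume comparison, there are points $x_i$ such that the balls $B(x_i,\iota(x_i)/20)$ cover $M$ and the balls of twice the radius have multiplicity at most $C$.

Take a smooth function $\varphi\ge0$ equal to $1$ on $[0,1/20]$ and to $0$ on $[1/10,\infty)$, and set
$$\lambda(x)=\sum_i\iota(x_i)\,\varphi\big(d(x,x_i)/\iota(x_i)\big).$$
By Hessian comparison,
$$c\iota\le\lambda\le C\iota,\qquad |\nabla\lambda|\le C,\qquad|\nabla^2\lambda|\le C/\iota.$$
The metric $\lambda^{-2}g$ is therefore complete, has $|K|\le C$, and has unit balls of volume at least $c$. By [10, Theorem 4.7], its injectivity radius is at least $c$. The area of $f$ has increased by at most a factor $C$.

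After a constant rescaling, Theorem A applies. It gives a simplicial cycle homologous to $f$ with at most $C\operatorname{Area}(f)$ triangles. Move this cycle slightly to make it transverse to the triangulation, and let $z$ be its intersection cocycle modulo two. Then $z$ vanishes on every four-simplex disjoint from the original simplicial cycle. By (i), at most $C\operatorname{Area}(f)$ four-simplices remain. Now apply Lemma 1. Q.E.D.

## 2. The Normal Euler Number and the Area

We first recall the opposite comparison, due to Thurston. Suppose $K\le-1$, and let $f:S\to M$ be a map of a closed connected oriented surface of genus $g\ge1$. Straighten a triangulation of $S$ with one vertex and $4g-2$ triangles. Each straight triangle has area at most $\pi$, so $f$ is homotopic to a map of area at most $(4g-2)\pi$. Applying this to finite covers of $S$ and dividing by the degree gives
$$\|f_*[S]\|_a\le2\pi|\chi(S)|.\tag{3}$$

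The surface given by Proposition 2 knows the homology class only modulo two. The next proposition shows that this is enough.

**Proposition 3.** *Let $M$ be an oriented smooth four-manifold without boundary. Let $\Sigma\subset M$ be a closed connected oriented locally flat surface whose inclusion is a homotopy equivalence, and suppose that $e(\Sigma)$ is even. If a closed locally flat surface $F$ is homologous to $\Sigma$ modulo two, then*
$$|e(\Sigma)-e(F)|\le8+4\beta(\Sigma)+4\beta(F).\tag{4}$$

*Proof.* Coefficients are $\mathbb Z_2$ unless indicated. Choose a compact connected smooth domain $M_0$ which contains $\Sigma\cup F$ in its interior and in which the two surfaces are homologous.

Their common dual class in $H^2(M)\cong H^2(\Sigma)$ is $e(\Sigma)$ modulo two, which is zero. So there are classes
$$u_\Sigma\in H^1(M\setminus\Sigma),\qquad u_F\in H^1(M\setminus F)$$
whose coboundaries are the Thom classes of the two surfaces. Their restrictions to $M\setminus\operatorname{int}M_0$ have the same coboundary in $H^2(M,M\setminus\operatorname{int}M_0)\cong H_2(M_0)$. After adding a class from $H^1(M)$ to $u_F$, we may assume that these restrictions agree.

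Let $X_\Sigma$ and $X_F$ be the corresponding double covers of $M$, branched along $\Sigma$ and $F$. Let $X_\Sigma^0$ and $X_F^0$ be their parts over $M_0$. The covers are isomorphic over $\partial M_0$. Thus $X_F^0\cup(-X_\Sigma^0)$ is a closed oriented manifold, which doubly covers the double of $M_0$. Its branch surface has normal Euler number $e(F)-e(\Sigma)$.

For a double cover $X\to Y$ of closed oriented four-manifolds, branched along a locally flat surface $B$, the $G$-signature theorem gives
$$\sigma(X)=2\sigma(Y)-\tfrac12e(B).$$
See [3, §6], and [25, §14B] for the topological category. A double has signature zero, so Novikov additivity yields
$$\sigma(X_F^0)-\sigma(X_\Sigma^0)=\tfrac12\big(e(\Sigma)-e(F)\big).\tag{5}$$

We bound these signatures without any assumption on the end of $M$. Let $n$ be the rank of the rational intersection form of $X_F^0$. Choose integral classes $a_1,\dots,a_n$ with nonsingular intersection matrix. The homomorphism
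$$H_2(X_F,\mathbb Z)\to\mathbb Z^n,\qquad x\mapsto(x\cdot a_1,\dots,x\cdot a_n),$$
has image free of rank $n$. Hence
$$|\sigma(X_F^0)|\le n\le\dim H_2(X_F).$$

Identify $F$ with its preimage in $X_F$. The transfer sequence
$$H_2(M,F)\to H_2(X_F,F)\to H_2(M,F)$$
is exact. Together with the exact sequences of the two pairs, it gives
$$\dim H_2(X_F)\le\dim H_2(F)+2\big(\dim H_2(M)+\dim H_1(F)\big)\le2+2\beta(F).$$
The same argument applies to $\Sigma$. Substituting in (5) gives (4). Q.E.D.

*Proof of Theorem 1.* Pass to the cover of $M$ with fundamental group $\pi_1(\Sigma)$. The surface lifts with the same normal bundle, and its inclusion becomes a homotopy equivalence. Put $e=\Sigma\cdot\Sigma$ and $\chi=\chi(\Sigma)$.

Straightening gives a map $f$, homotopic to the inclusion, of area at most $(4g-2)\pi\le3\pi|\chi|$. Multiply the metric by $b^2$. Now $-1\le K<0$ and
$$\operatorname{Area}(f)\le3\pi b^2|\chi|.$$

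Since $f(\Sigma)$ is compact, only finitely many nontrivial conjugacy classes of $\pi_1(M)$ contain an element which moves a point over $f(\Sigma)$ by at most $2$. Surface groups are residually finite. So there is a normal subgroup of finite even index $d$ which misses all these classes. Let $M'$ be the corresponding cover.

The preimage $\Sigma'$ of $\Sigma$ is connected, and its inclusion in $M'$ is a homotopy equivalence. It has
$$e(\Sigma')=de,\qquad \beta(\Sigma')=4+d|\chi|.$$
The lift of $f$ has area at most $3\pi b^2d|\chi|$, and the injectivity radius of $M'$ is at least $1$ along its image.

Proposition 2 gives a surface $F\subset M'$, homologous to $\Sigma'$ modulo two, with $\beta(F)+|e(F)|\le Cb^2d|\chi|$. Since $de$ is even, Proposition 3 applies:
$$d|e|\le|e(F)|+8+4(4+d|\chi|)+4\beta(F)\le Cb^2d|\chi|.$$
Divide by $d$.

For a plane bundle, take $\Sigma$ to be the zero section. In the real hyperbolic case $b=1$, and in the complex hyperbolic case $b=2$. Q.E.D.

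## 3. Plane Bundles and Optimal Pinching

Let $E\to\Sigma$ be as in the Introduction. Let $P(E)$ be the infimum of the numbers $b^2$ for which $E$ carries a complete metric with $-b^2\le K\le-1$. Anderson's theorem [2] says that $P(E)$ is finite.

**Theorem 2.** *One has*
$$c\left(1+\frac{|e|}{|\chi(\Sigma)|}\right)\le P(E)\le1+\frac{4|e|}{|\chi(\Sigma)|}.$$

*Proof.* The lower bound follows from Theorem 1 and $P(E)\ge1$.

For the upper bound we use a metric of Anderson's type. Put $k=e/|\chi(\Sigma)|$. Give $\Sigma$ a hyperbolic metric $g_\Sigma$, and give the unit circle bundle a connection form $\theta$ with $d\theta=\pm k\,dA$. With $\lambda^2=1+2|k|$, set
$$g=dr^2+h^2\theta^2+f^2g_\Sigma,\qquad f=\cosh\lambda r,\qquad h=\lambda^{-1}\sinh\lambda r.$$
This is a smooth complete metric on $E$.

Take an orthonormal frame in which $e_0$ is radial, $e_1$ is tangent to the circles, and $e_2,e_3$ are horizontal. Put $q=kh/(2f^2)$. Then
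$$q^2\le\frac{k^2}{16\lambda^2}\le\frac{|k|}{32}.$$
The formulas of O'Neill, Gauss and Codazzi give
$$K_{01}=K_{02}=K_{03}=-\lambda^2,\qquad K_{12}=K_{13}=-\lambda^2+q^2,$$
$$K_{23}=-\operatorname{sech}^2\lambda r-\lambda^2\tanh^2\lambda r-3q^2.$$
Up to the symmetries of the curvature tensor, the only other nonzero components are
$$R_{0123}=\mu,\qquad R_{0231}=R_{0312}=-\mu/2,\qquad |\mu|=|k|\,(h/f)'/f\le|k|.$$

A unit decomposable bivector $\xi$ satisfies $\xi_{01}\xi_{23}+\xi_{02}\xi_{31}+\xi_{03}\xi_{12}=0$. Its sectional curvature is therefore
$$\sum_{i<j}K_{ij}\xi_{ij}^2\pm3\mu(\xi_{02}\xi_{31}+\xi_{03}\xi_{12}).$$
The last term is at most $\frac32|k|(\xi_{02}^2+\xi_{31}^2+\xi_{03}^2+\xi_{12}^2)$ in absolute value.

The numbers $K_{01}$ and $K_{23}$ lie in $[-1-4|k|,-1]$. So do the other four $K_{ij}$, even after adding $\pm\frac32|k|$. Hence all sectional curvatures lie in this interval. Q.E.D.

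## 4. Linking in the Thin Part

Finite covers are of no help for Theorem 3. In a cover of degree $d$, its left side is multiplied by $d$ and its right side by $d^2$. We must therefore study cusps and Margulis tubes directly.

Write the points of $\mathbb R^3=\mathbb C\times\mathbb R$ as $x=(z,t)$, and put $r=|z|$. Consider the following three types of torsion-free discrete groups $G$ of orientation-preserving similarities.

* **(L)** $G$ is generated by $\gamma(z,t)=e^\ell(e^{i\theta}z,t)$, where $0<\ell\le1$.
* **(S)** $G$ is generated by $\gamma(z,t)=(e^{i\theta}z,t+\ell)$, where $\ell>0$.
* **(T)** $G$ consists of isometries, and its translation subgroup $G_0$ has rank $2$ or $3$ and index at most $6$.

Type (L) corresponds to a closed geodesic of length $\ell$. By the classification of complete flat three-manifolds [26, §3.5], every cusp of an oriented hyperbolic four-manifold has type (S) or (T).

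Put $X=\mathbb R^3\setminus\{0\}$ in case (L), and $X=\mathbb R^3$ otherwise. Let $\lambda_g$ be the similarity ratio of $g\in G$. In the cyclic cases we use the notation
$$\rho=|x|,\quad \tau=\log|x|,\quad s_k=2|\sinh(k\ell/2)|\qquad\text{in case (L)},$$
$$\rho=1,\quad\tau=t,\quad s_k=|k|\ell\qquad\text{in case (S)}.$$
Then $\tau(\gamma x)=\tau(x)+\ell$, and
$$D_k(x)^2:=\frac{|\gamma^kx-x|^2}{\lambda_{\gamma^k}}=s_k^2\rho^2+|e^{ik\theta}-1|^2r^2.\tag{6}$$
Define $H=\min_{k\ne0}D_k$. In case (T), let $H$ be the length of a shortest nonzero vector of $G_0$. In all cases $H(gx)=\lambda_gH(x)$, so the conformal metric $H^{-2}dx^2$ descends to $X/G$.

In the cyclic cases, $H$ has three further properties.

First, $H$ is $6$-Lipschitz. This follows from (6), since in case (L) only the $k$ with $s_k\le4$ compete in the minimum.

Second, $|gx-x|\ge H(x)/6$ for $g\ne1$. This is clear if $\lambda_g\ge1/4$. Otherwise $|gx-x|\ge3|x|/4$, while $H\le4|x|$.

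Third,
$$\ell\rho\le H\le C\big(\ell\rho+\sqrt{\ell\rho r}\big),\qquad\text{and hence}\qquad H^2\le C\ell\rho\,(r+H).\tag{7}$$
For the upper bound, put $N=1+\lfloor\sqrt{r/(\ell\rho)}\rfloor$. By the pigeonhole principle there is $1\le k\le N$ with $|e^{ik\theta}-1|\le2\pi/N$. Also $s_k\le2N\ell$, because $N\ell\le2$ in case (L). Now use (6).

**Proposition 4.** *Let $\alpha$ be a smooth exact $2$-form with compact support on $X/G$. Let $\nu$ be a measure of mass at most $m$ on $X/G$. Suppose that their lifts to $X$ satisfy*
$$H(x)^2|\alpha(x)|\le\nu\big(B(x,H(x)/100)\big),\tag{8}$$
*where norms and balls are Euclidean. Then $\alpha$ has a smooth $G$-invariant primitive $\eta$ with $H|\eta|\le Cm$.*

*Proof.* A ball as in (8) contains at most six points of any orbit, and $H$ varies on it by a bounded factor. Fubini's theorem therefore gives
$$\sup H^2|\alpha|\le Cm,\qquad\int_{X/G}H^{-1}|\alpha|\,dx\le Cm.\tag{9}$$

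*Case (T).* Scale so that $H=1$. We may replace $G$ by $G_0$ and average the resulting primitive over $G/G_0$. A reduced basis of $G_0$ gives a linear $C$-bilipschitz map of $X/G_0$ onto an orthogonal product. Its first two factors are circles of length at least $1$, and its third is such a circle or a line. By (8), the integral of $|\alpha|$ over any coordinate circle or line is at most $Cm$.

Let $\phi^i_s$ be translation in the $i$-th factor. If this factor is a circle of length $l$, let $P_i$ be averaging over it, and put
$$J_i=\int_0^l(s/l-1)\,(\phi^i_s)^*\iota_{\partial_i}\,ds.$$
If it is a line, put $P_i=0$ and $J_i=\int_{-\infty}^0(\phi^i_s)^*\iota_{\partial_i}\,ds$. In both cases $dJ_i+J_id=1-P_i$ on compactly supported forms.

In rank three, $P_3P_2P_1\alpha$ is exact and has constant coefficients, so it vanishes. Thus in either rank
$$\eta=J_1\alpha+J_2P_1\alpha+J_3P_2P_1\alpha$$
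is a primitive of $\alpha$. Each term is bounded by $Cm$.

*Cases (L) and (S).* Identify $\alpha$ with a divergence-free vector field $W$ on $X$. Form the Biot–Savart integral
$$V(p)=\frac1{4\pi}\int_XW(q)\times\Phi(p-q)\,dq,\qquad \Phi(v)=\frac v{|v|^3}.$$

The integral converges absolutely. In case (S), $W$ is bounded and supported in a solid cylinder. In case (L), $W=O(|q|^{-2})$. In the latter case exactness says that $W$ has no flux through spheres about the origin, so $\operatorname{div}W=0$ as a distribution on all of $\mathbb R^3$.

Hence $V$ is smooth on $X$ and $\operatorname{curl}V=W$. The formula is natural under orientation-preserving similarities, so the $1$-form $\eta$ dual to $V$ is $G$-invariant.

It remains to estimate $V$. Fix $p$, put $w=r+H$, and write $H_0,r_0,w_0$ for the values at $p$. Let $a>0$ be a sufficiently small absolute constant. On $B(p,aw_0)$ the function $H$ is comparable to $H_0$. For $r_0\le H_0$ this follows from the Lipschitz bound, and for $r_0>H_0$ it follows from (6).

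Take a smooth cutoff $\varphi$ equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. Write $\Phi=\Phi_0+\Phi_1+\Phi_2$, where
$$\Phi_0(v)=\varphi\Big(\frac{|v|}{aH_0}\Big)\Phi(v),\qquad\Phi_2(v)=\Big(1-\varphi\Big(\frac{|v|}{aw_0}\Big)\Big)\Phi(v).$$
By the first bound in (9), $\Phi_0$ contributes at most $Cm/H_0$ to $|V(p)|$. So does $\Phi_1$ when $r_0\le H_0$.

For the remaining contributions, unfold the integral over a fundamental domain of $G$. Let $L$ be the linear part of $\gamma$, and put $q_k=\gamma^kq$. By the second bound in (9), it suffices to prove that for all $q\in X$ and all vectors $v$,
$$\Big|\sum_k(L^kv)\times\Phi_j(p-q_k)\Big|\le\frac{C|v|}{H_0H(q)}.\tag{10}$$
Here either $j=2$, or $j=1$ and $r_0>H_0$. The assertion depends only on the orbit of $q$.

*The distant terms, $j=2$.* In case (L), rescale so that $\rho(p)=1$. In case (S), translate so that $\tau(p)=0$. Put $d_k=|p-q_k|$ and $\tau_k=\tau(q_k)$. The $\tau_k$ form an arithmetic progression with step $\ell$.

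A nonzero term has $d_k\ge aw_0/2$, and so $w(q_k)\le Cd_k$. By (7),
$$\frac{H_0H(q_k)}{d_k^2}\le C\ell\sqrt{w_0\,\rho(q_k)}\;d_k^{-3/2}.\tag{11}$$
Since $|L^kv|H(q)=|v|H(q_k)$, it is enough to bound the sum of (11) over the nonzero terms.

In case (S), and for $|\tau_k|\le1$ in case (L), the right side is at most $C\ell\sqrt{w_0}\,(w_0+|\tau_k|)^{-3/2}$. These terms sum to at most $C(1+\ell/w_0)$. This is bounded, since $\ell\le w_0$ by (7).

For $|\tau_k|>1$ in case (L), the right side is at most $C\ell\sqrt{w_0}\,e^{-|\tau_k|/2}$. Here $w_0\le5$, so these terms also have bounded sum.

*The intermediate terms, $j=1$ and $r_0>H_0$.* Taking absolute values would now lose a logarithm. Instead we pair the terms with indices $k$ and $-k$. The kernel $\Phi_1$ is odd, is supported in $|y|\le2ar_0$, and satisfies
$$|\Phi_1(y)|\le C(H_0+|y|)^{-2},\qquad|\nabla\Phi_1(y)|\le C(H_0+|y|)^{-3}.$$

We may assume that the orbit meets $B(p,aw_0)$, and that $q$ is its nearest point to $p$. Put $d=|p-q|$ and $D_k=D_k(q)$. Then $H(q)$ is comparable to $H_0$, and $r(q)$ to $r_0$. All nonzero terms have indices in the symmetric set
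$$I=\{k:D_k\le10ar_0\}.$$
By (6),
$$\|L^k-1\|\le CD_k/r_0\qquad(k\in I).\tag{12}$$

We also have, for every $D>0$,
$$\#\{k:D_k\le D\}\le C(1+D/H_0)^2.\tag{13}$$
To see this, consider the plane lattice of vectors
$$\big(k\ell\rho(q),\,(k\theta+2\pi n)r(q)\big),\qquad k,n\in\mathbb Z.$$
Its nonzero vectors have length at least $cH_0$. If $k=0$, or if $|k|\ell>1$ in case (L), this holds because $r(q)\ge cH_0$. Otherwise it follows from (6). On the other hand, each $k$ gives a lattice vector of length at most $\pi D_k/2$. This proves (13).

A term with $D_k\le10(d+H_0)$ is at most $C|v|(H_0+d)^{-2}$. By (13), all such terms together contribute at most $C|v|/H_0^2$.

For any other $k\in I$, put $y=q_k-q$. Its length is comparable to $D_k$, and by (12),
$$q_{-k}-q=-L^{-k}y=-y+O(D_k^2/r_0).$$
Since $a$ is small, the error is at most $D_k/10$. The oddness of $\Phi_1$, its gradient bound and (12) now give
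$$\big|(L^kv)\times\Phi_1(p-q_k)+(L^{-k}v)\times\Phi_1(p-q_{-k})\big|\le C|v|\Big(\frac d{D_k^3}+\frac1{r_0D_k}\Big).$$
By (13), the pairs with $D<D_k\le2D$ contribute at most
$$\frac{C|v|}{H_0^2}\Big(\frac dD+\frac D{r_0}\Big).$$
Summing over dyadic $D$ between $10(d+H_0)$ and $r_0$ gives at most $C|v|/H_0^2$. This proves (10). Q.E.D.

## 5. The Intersection Form and the Area Norm

We prove Theorem 3 in its dual form.

**Proposition 5.** *Let $M$ be a complete oriented hyperbolic four-manifold, and let $Z$ be a smooth real singular $2$-cycle of mass $m$. Then the dual class of $[Z]$ in $H^2(M,\mathbb R)$ contains a smooth closed form of pointwise norm at most $Cm$.*

*Proof.* We smooth the cycle, and then correct the resulting form in the thin part.

*The thin part.* Fix a Margulis constant $\varepsilon$ for $\mathbb H^4$. Consider the components $T$ of $\{\operatorname{inj}<\varepsilon/2\}$ which are cusps, or tubes with core length at most $\ell_0$. The constant $\ell_0\le1$ is chosen below. In upper half-space coordinates $(x,h)$, the stabilizer $G$ of a lift of $T$ has type (L), (S) or (T).

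In case (L), the displacement $d$ of $(x,h)$ under $\gamma^k$ satisfies
$$4\sinh^2(d/2)=D_k(x)^2/h^2+s_k^2.$$
For a Euclidean isometry $g$, one has $2\sinh(d/2)=|gx-x|/h$. In case (L) we also have $s_k\le D_k/|x|$, and $H\le C\sqrt\ell\,|x|$ by (7). So in all three cases the least displacement under $G\setminus\{1\}$ satisfies
$$c\min(1,H/h)\le d_{\min}(x,h)\le H/h+C\sqrt{\ell_0}.\tag{14}$$

By smoothing on $X/G$, choose a smooth function $H_*$ with
$$H_*(gx)=\lambda_gH_*(x),\qquad H/2\le H_*\le2H,\qquad|\nabla H_*|\le C.$$
The function $u=h/H_*(x)$ is $G$-invariant. In a tube we set $u=\infty$ on the core.

Choose absolute constants $A$ large and $\ell_0$ small, so that $d_{\min}\le\varepsilon/2$ on $\{u\ge A\}$. Then choose $\delta\le\varepsilon/8$ with $2A\sinh\delta\le1/100$. The set $\{u\ge A\}/G$ is closed in $M$, and its $\delta$-neighborhood lies in $T$. By (14), the injectivity radius of $M$ is at least $c$ outside the union of the sets $\{u>2A\}/G$.

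*Smoothing.* Take a Thom form of $T\mathbb H^4$ which is invariant under orientation-preserving isometries and is supported in the open disc bundle of radius $\delta$; see [22]. It descends to $TM$. Pull it back over $Z$ and push it forward by the exponential map. With a suitable choice of sign, this gives a smooth closed compactly supported form $\omega$ dual to $[Z]$.

Let $\mu$ be the mass measure of $Z$. The lifts to $\mathbb H^4$ satisfy
$$|\omega(p)|\le C\mu(B(p,\delta)).\tag{15}$$
Consequently $|\omega|\le Cm$ outside the sets $\{u>2A\}/G$.

*Correction.* Only finitely many $T$ meet the support of $\omega$. Fix one, and let $\alpha$ be the restriction of $\omega$ to the hypersurface $\{u=A\}/G\cong X/G$. It has compact support. It is also exact. For a tube this holds because $H^2(T,\mathbb R)=0$. For a cusp, the restrictions to different levels of $u$ are cohomologous, and they vanish on high levels.

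Restrict $\mu$ to the $\delta$-neighborhood of this hypersurface, and project it vertically to $X/G$. The resulting measure has mass at most $m$. A hyperbolic $\delta$-ball about $(x,AH_*(x))$ projects into $B(x,H(x)/100)$. So (15) gives (8), with $\nu$ a bounded multiple of the projected measure. Proposition 4 provides a primitive $\eta_0$ of $\alpha$ with $H|\eta_0|\le Cm$.

In the coordinates $(x,u)$, set
$$\eta=\eta_0+\int_A^u\iota_{\partial_u}\omega\,du.$$
Then $d\eta=\omega$ on $\{A\le u<\infty\}$. On the band $A\le u\le2A$, the hyperbolic metric is $C$-bilipschitz to $H^{-2}dx^2+du^2$. Therefore $|\eta|\le Cm$ on this band.

Take a fixed smooth function $\psi(u)$ which vanishes near $u=A$ and equals $1$ for $u\ge3A/2$. On $\{u\ge A\}/G$, replace $\omega$ by
$$\omega'=\omega-d(\psi\eta).$$
This form vanishes for $u\ge3A/2$, so in a tube it extends by zero over the core. It is smooth, closed and bounded by $Cm$.

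The cohomology class is unchanged. In a cusp, $\psi\eta$ extends by zero to a smooth form on $M$. In a tube, $\omega-\omega'$ has compact support in $T\cong S^1\times\mathbb R^3$, and $H^2_c(T,\mathbb R)=0$. Making this correction in every $T$ gives the required form. Q.E.D.

*Proof of Theorem 3.* Represent $x$ and $y$ by cycles of masses $m$ and $m'$. Integrate the form given by Proposition 5 for the first cycle over the second. This gives $|x\cdot y|\le Cmm'$, and we take the infimum over both cycles. The assertion about surfaces follows from (3). Q.E.D.

## References

[1] S. Anan'in, P. V. Chiovetto, *A couple of real hyperbolic disc bundles over surfaces*, Groups Geom. Dyn. **14** (2020).

[2] M. T. Anderson, *Metrics of negative curvature on vector bundles*, Proc. Amer. Math. Soc. **99** (1987), 357–363.

[3] M. F. Atiyah, I. M. Singer, *The index of elliptic operators III*, Ann. of Math. **87** (1968), 546–604.

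[4] I. Belegradek, *Intersections in hyperbolic manifolds*, Geom. Topol. **2** (1998), 117–144.

[5] I. Belegradek, *Pinching, Pontrjagin classes, and negatively curved vector bundles*, Invent. Math. **144** (2001), 353–379.

[6] J.-D. Boissonnat, R. Dyer, A. Ghosh, *Delaunay triangulation of manifolds*, Found. Comput. Math. **18** (2018), 399–431.

[7] B. H. Bowditch, *Bilipschitz triangulations of riemannian manifolds*, preprint, 2020.

[8] J. Brock, N. Dunfield, *Norms on the cohomology of hyperbolic 3-manifolds*, Invent. Math. **210** (2017), 531–558.

[9] J. Cheeger, M. Gromov, *Bounds on the von Neumann dimension of $L^2$-cohomology and the Gauss–Bonnet theorem for open manifolds*, J. Differential Geom. **21** (1985), 1–34.

[10] J. Cheeger, M. Gromov, M. Taylor, *Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds*, J. Differential Geom. **17** (1982), 15–53.

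[11] A. Davies, A. Juhász, M. Lackenby, N. Tomašev, *The signature and cusp geometry of hyperbolic knots*, Geom. Topol. **28** (2024).

[12] D. B. A. Epstein et al., *Word Processing in Groups*, Jones and Bartlett, 1992.

[13] M. Freedman, F. Quinn, *Topology of 4-Manifolds*, Princeton University Press, 1990.

[14] M. Gromov, H. B. Lawson, W. Thurston, *Hyperbolic 4-manifolds and conformally flat 3-manifolds*, Publ. Math. IHES **68** (1988), 27–45.

[15] M. Kapovich, *Flat conformal structures on 3-manifolds I: the existence problem*, J. Differential Geom. **38** (1993), 191–215.

[16] M. Kapovich, *On hyperbolic 4-manifolds fibered over surfaces*, preprint, 1993.

[17] M. Kapovich, *Kleinian groups in higher dimensions*, in: Geometry and Dynamics of Groups and Spaces, Progr. Math. **265**, Birkhäuser, 2008.

[18] N. H. Kuiper, *Hyperbolic 4-manifolds and tesselations*, Publ. Math. IHES **68** (1988), 47–76.

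[19] A. S. Levine, D. Ruberman, S. Strle, *Nonorientable surfaces in homology cobordisms*, Geom. Topol. **19** (2015), 439–494.

[20] F. Luo, *Möbius structures on Seifert manifolds I*, J. Differential Geom. **42** (1995).

[21] W. S. Massey, *Proof of a conjecture of Whitney*, Pacific J. Math. **31** (1969), 143–156.

[22] V. Mathai, D. Quillen, *Superconnections, Thom classes, and equivariant differential forms*, Topology **25** (1986), 85–110.

[23] A. Reznikov, *Harmonic maps, hyperbolic cohomology and higher Milnor inequalities*, Topology **32** (1993), 899–907.

[24] A. Reznikov, *Yamabe spectra*, arXiv preprint, November 1994.

[25] C. T. C. Wall, *Surgery on Compact Manifolds*, Academic Press, 1970.

[26] J. A. Wolf, *Spaces of Constant Curvature*, McGraw-Hill, 1967.
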